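\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Weak Galerkin Algorithm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pT}{{\partial T}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\epsilon}

\title{A Weak Galerkin Method with Bounded Stencil\\
for Degenerate Bellman Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A weak Galerkin (WG) scheme is constructed for the Dirichlet problem for
Hamilton--Jacobi--Bellman equations with anisotropic and possibly
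degenerate diffusion. The numerical solution maximizes its integral among
discrete subsolutions. These are defined by a discrete weak gradient and a
discrete weak Hessian, with the stabilizer acting as a constraint. Every
constraint involves a single element of a polytopal mesh, so the stencil is
bounded, and no monotonicity is required. Under a standard barrier
condition, the scheme converges uniformly whenever the problem has a
continuous viscosity solution. For a solution of class $C^{0,\beta}$,
elements of degree $k\ge1$ give the maximum norm error
$O(h^{\beta k/(k+2)}|\log h|)$. The order approaches the best possible value
$\beta$ as $k$ grows. For Lipschitz solutions it exceeds the classical order
$1/2$ as soon as $k\ge3$. The maximum norm estimate comes from a chain rule
for discrete weak derivatives. The results cover the Monge--Amp\`ere
equation, and the interior unknowns can be eliminated element by element.
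\end{abstract}

\section{Introduction}

The subject of this paper is the Bellman equation of stochastic control on a
bounded open set $\Omega\subset\R^d$, $d\ge2$. The unknown function $u$ is
required to satisfy
\begin{align}
F(x,u,\nabla u,\nabla^2u)&=0\quad\text{in }\Omega,\label{pde}\\
u&=g\quad\text{on }\partial\Omega,\label{bc}
\end{align}
in the viscosity sense, where
\[
F(z,r,p,X)=\sup_{a\in\mathcal A}
\big\{-A^a(z):X-b^a(z)\cdot p+c^a(z)r-f^a(z)\big\},
\qquad A^a=\sigma^a(\sigma^a)^{\top}.
\]
The control set $\mathcal A$ is arbitrary. The matrices $A^a$ may have any
rank, and their kernels may turn with $z$ and $a$.

When a comparison principle holds, $u$ is the largest subsolution. A
variational form of \eqref{pde}--\eqref{bc} is therefore the convex program
\begin{equation}\label{program}
\text{maximize }\int_\Omega v\quad\text{subject to}\quad
F(x,v,\nabla v,\nabla^2v)\le0\text{ in }\Omega,\quad
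v\le g\text{ on }\partial\Omega.
\end{equation}

The numerical analysis of \eqref{pde} rests largely on the theorem of Barles
and Souganidis \cite{BS} for monotone schemes; see the survey \cite{NSZ}.
Monotonicity has two costs. The first is the stencil. A consistent monotone
scheme cannot treat all diffusion matrices with a fixed stencil
\cite{MW,Kocan}, so general degenerate equations are approximated with
stencils whose width, measured in cells, tends to infinity \cite{DJ,FJ}. The
second is the order. For Lipschitz data, Barles and Jakobsen \cite{BJ05}
obtained $h^{1/5}$ for a broad class of difference schemes. Krylov
\cite{K05} obtained $h^{1/2}$ when the diffusion splits along finitely many
fixed directions; see \cite{DK} for domains. The order $2/3$ of \cite{K14}
needs uniform ellipticity and more regular data. The convergent methods with
compact stencils that we know of restrict the equation. They assume isotropic
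diffusion \cite{JS}, the Cordes condition \cite{SS}, or uniform ellipticity
\cite{FL,GT}. To our knowledge the following two questions have remained
open for general degenerate Bellman equations.
\begin{itemize}
\item[(Q1)] Is there a uniformly convergent scheme with a bounded stencil?
\item[(Q2)] Can any scheme, with any stencil, be shown to converge in the
maximum norm at an order above $1/2$ when the data and the solution are only
Lipschitz?
\end{itemize}

Weak Galerkin methods originate in \cite{WY}. Our starting point is the
method of Mu, Wang, Ye and Zhang \cite{MWYZ} for the Maxwell equations. There
a function has independent values inside and on the boundary of each
polyhedron. Its derivatives are defined by duality, so that they commute with
$L^2$ projections, and a stabilizer ties the two sets of values together. We
carry this construction over to \eqref{program}, using the weak Hessian of
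Wang and Wang \cite{WW14,WW18}.

The resulting scheme answers both questions affirmatively, under assumptions
(A1)--(A3) below. It converges uniformly on all shape regular quasi-uniform
polytopal meshes (Corollary~\ref{cor:conv}). If $u$, $c^a$ and $f^a$ are of
class $C^{0,\beta}$, then elements of degree $k$ give
\begin{equation}\label{headline}
\|u-u_0\|_{L^\infty(\Omega)}\le C\,h^{\beta k/(k+2)}\,|\log h|
\end{equation}
(Corollary~\ref{cor:rate}). For $\beta=1$ the orders are
$\frac13,\frac12,\frac35,\frac23,\frac57,\dots$, up to the logarithm. No
method that uses $O(h^{-d})$ values of the data can have an order above
$\beta$. Each part of the WG construction has its own role in the proof. The
commuting property makes the projection of a smooth subsolution admissible.
Duality shows that the mollification of any admissible function is almost a
subsolution, even though the jump terms in its weak Hessian may be much
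larger than the error. The stabilizer yields a chain rule for weak
derivatives.

Several ideas are borrowed. The formulation \eqref{program} is classical
\cite{FV}. Its restriction to finite dimensional spaces underlies approximate
linear programming \cite{dFVR} and the polynomial and piecewise polynomial
hierarchies of \cite{LHPT,KHJ,HER}. These are the closest earlier methods,
and their guarantees concern the value of the objective, that is, a weighted
$L^1$ error. Inequality constraints on a weak Hessian were used for convexity
in \cite{AM}. Smoothing a subsolution by displacing the coefficients is due to
Krylov \cite{K00}; see also \cite{BJ02}. Exponential test functions are a
standard tool in elliptic theory. The new step is Theorem~\ref{thm:exp}. It
shows that the exponential of the error is a feasible direction for the
discrete program. This turns optimality in $L^1$ into an estimate in
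$L^\infty$ without any discrete maximum principle.

Section~\ref{sec:prelim} lists the assumptions, and Section~\ref{sec:weak}
recalls the weak derivatives. The scheme is stated in Section~\ref{sec:alg}.
Section~\ref{sec:eq} contains three consistency relations, and
Section~\ref{sec:prep} constructs a comparison function. The error analysis
occupies Sections~\ref{sec:err} and~\ref{sec:max}. Section~\ref{sec:impl}
describes the elimination of interior unknowns and the limits of the results.

\section{Preliminaries and Notations}\label{sec:prelim}

We write $(\cdot,\cdot)_D$ and $\langle\cdot,\cdot\rangle_{\partial D}$ for
$L^2$ inner products, $\|\cdot\|_D$ for the $L^2$ norm, and
$\|\cdot\|_{\infty,D}$ for the maximum norm. The symbol $P_k$ stands for
polynomials of degree at most $k$. Put
$\rho(x)=\operatorname{dist}(x,\R^d\setminus\Omega)$. Fix a smooth
$\eta\ge0$ with integral one and support in the open ball $B(0,1/2)$, and let
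$\eta_r=r^{-d}\eta(\cdot/r)$. The operator with coefficients frozen at $z$ is
\[
L^a_z\psi=-A^a(z):\nabla^2\psi-b^a(z)\cdot\nabla\psi+c^a(z)\psi .
\]
Viscosity solutions are understood as in \cite{CIL}. We assume the following.
\begin{itemize}
\item[(A1)] On $\overline\Omega$, and uniformly in $a$, all coefficients are
bounded, $\sigma^a$ and $b^a$ are Lipschitz, and $c^a$ and $f^a$ are
uniformly continuous. Moreover $c^a\ge0$.
\item[(A2)] There is $\Psi\in C^\infty(\R^d)$ with $\Psi(x)\ge2$ and
$L_x^a\Psi(x)\ge2$ for all $x\in\overline\Omega$ and $a\in\mathcal A$.
\item[(A3)] Equation \eqref{pde} has a viscosity solution
$u\in C(\overline\Omega)$ with $u=g$ on $\partial\Omega$.
\end{itemize}
The barrier condition (A2) holds with a constant $\Psi$ if $c^a\ge c_0>0$.
It holds with a quadratic $\Psi$ if $b^a=0$ and
$\operatorname{tr}A^a\ge c_0>0$. Conditions for (A3), and for H\"older or
Lipschitz continuity of $u$, can be found in \cite{CIL,IL,DK}. We need no
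regularity of $\partial\Omega$.

Let $\mu$ be a concave nondecreasing modulus of continuity, positive on
$(0,\infty)$, that is common to $u$ and to all $c^a$ and $f^a$. Then
$\mu(r)\le\max\{1,r/\ell\}\mu(\ell)$ for $r,\ell>0$. We extend $u$ to $\R^d$
with the same modulus and the same maximum norm.

Constants $C$ depend only on $d$, $k$, $\operatorname{diam}\Omega$, $\Psi$,
$\|u\|_{\infty,\Omega}$, the bounds and Lipschitz constants in (A1), and the
numbers $\gamma$ and $C_*$ of Section~\ref{sec:alg}. A length $\ell$ will be
assumed to satisfy $\ell\le\ell_0$. The threshold $\ell_0\in(0,\frac12]$
depends on the same quantities and on $\mu$, and is decreased finitely many
times. In particular, by (A1) and (A2),
\begin{equation}\label{barrier}
\Psi\ge1\text{ within distance $\ell$ of }\Omega,\qquad
L^a_z\Psi(x)\ge1\quad\text{if }x,z\in\overline\Omega,\ |x-z|\le\ell .
\end{equation}

\section{Weak Derivatives}\label{sec:weak}

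A \emph{weak function} on a polytope $T$ is a triple $v=\{v_0,v_b,v_g\}$ with
$v_0\in L^2(T)$, $v_b\in L^2(\pT)$ and $v_g\in[L^2(\pT)]^d$. The last two
components stand for the value and the gradient on $\pT$, and are independent
of $v_0$. A smooth function $\psi$ is identified with
$\{\psi,\psi|_\pT,\nabla\psi|_\pT\}$. For a smooth $\phi:\R\to\R$ and a
bounded weak function $v$ we define
\begin{equation}\label{compose}
\phi(v)=\{\phi(v_0),\ \phi(v_b),\ \phi'(v_b)v_g\}.
\end{equation}
Throughout, $k\ge1$ is fixed and $\bn$ is the outer unit normal.

\subsection{Weak gradient and its discrete version}

\begin{defi}[\cite{WY,MWYZ}]
The weak gradient of $v$ is the functional
\[
G_T(v,q)=-(v_0,\nabla\cdot q)_T+\langle v_b,q\cdot\bn\rangle_\pT
\]
on smooth vector fields $q$. The discrete weak gradient
$\nabla_wv\in[P_{k-1}(T)]^d$ is determined by $(\nabla_wv,q)_T=G_T(v,q)$ for
all $q\in[P_{k-1}(T)]^d$.
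\end{defi}

For smooth $v_0$, integration by parts gives
\begin{equation}\label{G}
G_T(v,q)=(\nabla v_0,q)_T+\langle v_b-v_0,q\cdot\bn\rangle_\pT .
\end{equation}

\subsection{Weak Hessian and its discrete version}

\begin{defi}[\cite{WW14,WW18}]
The weak Hessian of $v$ is the functional
\[
H_T(v,\tau)=(v_0,\nabla\cdot\nabla\cdot\tau)_T
-\langle v_b,(\nabla\cdot\tau)\cdot\bn\rangle_\pT
+\langle v_g,\tau\bn\rangle_\pT
\]
on smooth symmetric matrix fields $\tau$. The discrete weak Hessian
$\nabla_w^2v$ is the symmetric matrix field with entries in $P_{k-1}(T)$ such
that $(\nabla^2_wv,\tau)_T=H_T(v,\tau)$ for all $\tau$ of the same kind.
\end{defi}

For smooth $v_0$ we have
\begin{equation}\label{H}
H_T(v,\tau)=(\nabla^2v_0,\tau)_T
-\langle v_b-v_0,(\nabla\cdot\tau)\cdot\bn\rangle_\pT
+\langle v_g-\nabla v_0,\tau\bn\rangle_\pT .
\end{equation}
We also write $\nabla_w^0v=v_0$ and $\nabla_w^1v=\nabla_wv$.

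\section{Numerical Algorithms}\label{sec:alg}

Let $\T_h$ be a finite family of closed polytopes with disjoint interiors,
each of which meets $\Omega$. The interior $\Omega_h$ of their union is
assumed to contain $\Omega$. The boundary of each element is divided into
flat faces, and every face either is shared by two elements or lies on
$\partial\Omega_h$. For some fixed $\gamma>0$ we require that
\begin{itemize}
\item each $T$ has diameter at most $h$, has at most $1/\gamma$ faces, and
contains a ball $B(x_T,\gamma h)$;
\item each face contains a $(d-1)$-dimensional ball of radius $\gamma h$.
\end{itemize}
Let $B_T\supset T$ be the closed ball of radius $h$ about $x_T$. The finite
element space is
\[
V_h=\big\{v=\{v_0,v_b,v_g\}:\ v_0|_T\in P_k(T),\ v_b|_e\in P_k(e),\
v_g|_e\in[P_{k-1}(e)]^d\big\},
\]
where $v_b$ and $v_g$ are single valued on each face $e$.

The scheme has a smoothing length $\eps$, a boundary layer width $\ell$, and
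a tolerance $\delta>0$. We always assume that
\begin{equation}\label{param}
h^k\le\eps^{k+2},\qquad \eps\le\ell\le\ell_0 .
\end{equation}
In terms of $\kappa=h/\eps$, the first condition reads
\begin{equation}\label{kappa}
h^{-2}\kappa^{k+2}=\eps^{-2}\kappa^k\le1 .
\end{equation}
Thus $\kappa\le\eps^{2/k}$, and we may suppose that $\kappa\le1/2$.

Define a stabilizer and a local seminorm by
\begin{align}
s_T(v)&=\|v_0-v_b\|_{\infty,\pT}+h\|\nabla v_0-v_g\|_{\infty,\pT},\notag\\
|v|_T&=\kappa^{-(k+1)}s_T(v)
+\sum_{j=1}^k\eps^j\|\nabla^jv_0\|_{\infty,B_T}.\label{seminorm}
\end{align}
The algorithm may use any seminorm $N_T$ on $V_h|_T$ with
$C_*^{-1}|v|_T\le N_T(v)\le C_*|v|_T$. Scaled $L^2$ norms in place of the
maximum norms give a quadratic stabilizer, as in \cite{MWYZ}. Maxima of
coefficients in scaled orthonormal bases give a polyhedral one.

On each $T$ choose a quadrature rule with nodes $X_T\subset T$ and weights
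$\omega_x>0$ that is exact on $P_{2k-2}(T)$. By Tchakaloff's theorem
\cite{Tch}, at most $\dim P_{2k-2}$ nodes are needed. For $k=1$ the single
node $x_T$ will do. Values at a node of $X_T$ always refer to the polynomials
on $T$. Let $Z=(\eps/\sqrt d)\,\mathbb Z^d$, so that every point of $\R^d$ is
within $\eps/2$ of $Z$, and put
\[
Z(x)=\{z\in Z:\ |z-x|\le\eps\}.
\]
The size of $Z(x)$ is bounded in terms of $d$. An element is called
\emph{interior} if $\rho>2\ell$ on it, and a \emph{boundary element}
otherwise. Let $\hat x_T$ be a point of $\partial\Omega$ closest to $x_T$.

\begin{algorithm}
Call $v\in V_h$ \emph{admissible} if
\begin{align}
F\big(z,v_0(x),\nabla_wv(x),\nabla_w^2v(x)\big)&\le0
&&\text{for interior $T$, }x\in X_T,\ z\in Z(x),\label{c1}\\
v_0(x_T)&\le g(\hat x_T)&&\text{for boundary elements }T,\label{c2}\\
N_T(v)&\le\delta&&\text{for all }T.\label{c3}
\end{align}
Find an admissible $u_h=\{u_0,u_b,u_g\}$ that maximizes $\int_{\Omega_h}u_0$.
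\end{algorithm}

Each constraint contains only the unknowns of one element and its faces. The
lengths $\eps$ and $\ell$ affect scalings and the points where the data are
read, but do not widen the coupling. The maximizer need not be unique, and
need not be found exactly. By a \emph{WG solution} we mean any admissible
$u_h$ whose integral is within $\delta h^d$ of the maximum.

\begin{lemma}\label{lem:exist}
If an admissible function exists, then the maximum is attained.
\end{lemma}

\begin{proof}
The admissible set is closed. For admissible $v$, \eqref{c3} gives
$|v_0-v_0(x_T)|\le C\kappa\delta$ on $T$ and $|v_0-v_b|\le C\kappa\delta$ on
$\pT$. Hence
\begin{equation}\label{neighbor}
|v_0(x_T)-v_0(x_{T'})|\le C\kappa\delta
\quad\text{if $T$ and $T'$ share a face.}
\end{equation}
Every element is linked through shared faces to one with a face on
$\partial\Omega_h$, and the latter is a boundary element. By \eqref{c2} and
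\eqref{neighbor}, $v_0$ is bounded above uniformly over the admissible set.
On a superlevel set of the objective the element means of $v_0$ are then
bounded below as well, and \eqref{c3} bounds all other unknowns. The
superlevel sets are therefore compact.
\end{proof}

An admissible function is constructed in Lemma~\ref{lem:star}.

\section{Error Equations}\label{sec:eq}

Let $Q_0$, $Q_b$, $Q_g$ and $\Q_h$ be the $L^2$ projections onto $P_k(T)$,
$P_k(e)$, $[P_{k-1}(e)]^d$ and $P_{k-1}(T)$. Set
$Q_hv=\{Q_0v_0,Q_bv_b,Q_gv_g\}$. By the mesh assumptions, scaled $L^2$ norms
and maximum norms of polynomials are uniformly equivalent on $T$ and $B_T$,
and also on each face. The four projections are thus bounded in the maximum
norm. Comparison with a Taylor polynomial and the inverse inequality give,
for $0\le j\le m\le k+1$,
\begin{equation}\label{approx}
\begin{aligned}
\|\nabla^j(\psi-Q_0\psi)\|_{\infty,B_T}
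&\le Ch^{m-j}\|\nabla^m\psi\|_{\infty,B_T},\\
\|\psi-\Q_h\psi\|_{\infty,B_T}&\le Ch^k\|\nabla^k\psi\|_{\infty,B_T}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:commute}
Let $v$ be a bounded weak function on $T$ with $v_0\in C^{k+2}(B_T)$. Then,
for $j=1,2$,
\begin{equation}\label{commute}
\nabla_w^jQ_hv=\nabla_w^jv,\qquad
\|\nabla_w^jv-\Q_h\nabla^jv_0\|_{\infty,T}\le Ch^{-j}s_T(v).
\end{equation}
In particular, $\nabla^j_wQ_h\psi=\Q_h\nabla^j\psi$ for smooth $\psi$.
Moreover,
\begin{equation}\label{consist}
|Q_hv|_T+\sum_{j=0}^2\|\nabla_w^jQ_hv-\nabla^jv_0\|_{\infty,T}\le C\,m_T(v),
\end{equation}
where
\[
m_T(v)=\kappa^{-(k+2)}s_T(v)
+\max_{1\le j\le k+2}\eps^j\|\nabla^jv_0\|_{\infty,B_T}.
\]
\end{lemma}

\begin{proof}
In the definition of $\nabla_w^jv$, every component of $v$ is tested against
polynomials of degree at most $k-1$. These integrals are unchanged by $Q_h$,
which proves the identity. Now take $\tau=\nabla_w^2v-\Q_h\nabla^2v_0$ in
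\eqref{H}. This gives
\[
h^d\|\tau\|_{\infty,T}^2\le C\|\tau\|_T^2
\le Ch^{d-2}s_T(v)\|\tau\|_{\infty,T}.
\]
The case $j=1$ follows in the same way from \eqref{G}.

Next, \eqref{approx} with $m=j$ gives
$\|\nabla^jQ_0v_0\|_{\infty,B_T}\le C\|\nabla^jv_0\|_{\infty,B_T}$ for
$j\le k$. On a face we have $Q_0v_0-Q_bv_b=Q_b(Q_0v_0-v_b)$ and
$\nabla Q_0v_0-Q_gv_g=Q_g(\nabla Q_0v_0-v_g)$. Hence
\[
s_T(Q_hv)\le Cs_T(v)+Ch^{k+1}\|\nabla^{k+1}v_0\|_{\infty,B_T}
\le C\kappa^{k+1}m_T(v).
\]
This bounds $|Q_hv|_T$. For $j=1,2$, \eqref{commute}, \eqref{approx} and
\eqref{kappa} yield
\[
\|\nabla_w^jQ_hv-\nabla^jv_0\|_{\infty,T}
\le C\big(h^{-j}\kappa^{k+2}+\eps^{-j}\kappa^k\big)m_T(v)\le Cm_T(v).
\]
The term with $j=0$ is at most $C\kappa^{k+1}m_T(v)$ by \eqref{approx}.
\end{proof}

For $v\in V_h$ and $j=1,2$ we have $\Q_h\nabla^jv_0=\nabla^jv_0$, so
\eqref{commute} implies
\begin{equation}\label{lift}
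\|\nabla_w^jv-\nabla^jv_0\|_{\infty,T}\le Ch^{-j}\kappa^{k+1}|v|_T,\qquad
\|\nabla^j_wv\|_{\infty,T}\le C\eps^{-j}|v|_T .
\end{equation}
If $h^k=\eps^{k+2}$, the first bound allows the weak and the elementwise
Hessian of an admissible function to differ by an amount of order
$\delta/\kappa\gg\delta$. It is the weak Hessian that survives mollification,
as the next lemma shows.

\begin{lemma}\label{lem:average}
Let $v$ be admissible and let $V=\eta_\eps*v_0$.
\begin{itemize}
\item[(a)] If $B\subset\Omega$ is an open ball of radius at most $2\eps$, then
the values of $v_0$ on the elements meeting $B$ differ by at most $C\delta$.
\item[(b)] If $\rho(y)>\eps$, there are weights $\pi_{T,x}\ge0$, $x\in X_T$,
which sum to one, vanish unless $|x-y|<\eps/2$, and satisfy
\begin{equation}\label{average}
\Big|\nabla^jV(y)-\sum_T\sum_{x\in X_T}\pi_{T,x}\nabla_w^jv(x)\Big|
\le C\delta,\qquad j=0,1,2 .
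\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(a) Two elements meeting $B$ can be joined by a segment in $B$ that changes
elements only through the relative interiors of faces. The elements met by
the segment lie in a set of volume $C\eps h^{d-1}$, so there are at most
$C/\kappa$ of them. Sum \eqref{neighbor} along a chain of such elements
without repetition.

(b) Let $\chi=\eta_\eps(y-\cdot)$, and let $\chi_T$ be its Taylor polynomial
of degree $k-1$ at $x_T$. Then
\begin{equation}\label{chi}
\|\chi-\chi_T\|_{\infty,T}+h\|\nabla(\chi-\chi_T)\|_{\infty,T}
\le C\eps^{-d}\kappa^k .
\end{equation}
Only $O(\kappa^{-d})$ elements meet the support of $\chi$, and on the others
$\chi=\chi_T=0$. Put $S=\sum_T\sum_{x\in X_T}\omega_x\chi(x)$. The rules
integrate $\chi_T$ exactly, so \eqref{chi} gives
$|S-1|\le C\kappa^k\le C\eps^2$. Thus $S>0$ for small $\ell_0$, and we set
$\pi_{T,x}=\omega_x\chi(x)/S$. For $j=0$, \eqref{average} follows from (a).

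Let $Y$ be a constant symmetric matrix with $|Y|=1$. The face terms in
$\sum_TH_T(v,Y\chi)$ cancel, because $v_b$ and $v_g$ are single valued and
$\chi$ has compact support in $\Omega$. Therefore
\[
Y:\nabla^2V(y)=\sum_TH_T(v,Y\chi_T)+\sum_TH_T\big(v,Y(\chi-\chi_T)\big).
\]
By \eqref{H}, \eqref{chi} and \eqref{c3}, each term of the last sum is at
most
\[
Ch^d\eps^{-d}\kappa^k\big(\eps^{-2}+h^{-2}\kappa^{k+1}\big)\delta
\le C\kappa^d\delta .
\]
Since $\chi_T\nabla_w^2v$ has degree at most $2k-2$,
\[
H_T(v,Y\chi_T)=\sum_{x\in X_T}\omega_x\chi_T(x)\,Y:\nabla_w^2v(x).
\]
Replacing $\chi_T(x)$ by $\chi(x)$ here costs at most
$Ch^d\eps^{-d}\kappa^k\eps^{-2}\delta\le C\kappa^d\delta$, by \eqref{lift},
\eqref{chi} and \eqref{kappa}. Summing over the elements, we find
\[
\Big|\nabla^2V(y)-S\sum_T\sum_{x\in X_T}\pi_{T,x}\nabla_w^2v(x)\Big|
\le C\delta .
\]
Dropping the factor $S$ costs $C\kappa^k\eps^{-2}\delta\le C\delta$. This
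proves the case $j=2$. For $j=1$ use $G_T$ and \eqref{G}; all the error terms
are smaller.
\end{proof}

The third relation is the chain rule. For $\Lambda>0$ let
\begin{equation}\label{phi}
\phi(t)=\Lambda\big(\exp(t/\Lambda)-1\big).
\end{equation}
Then $\phi'>0$, $\phi''>0$, and $\phi(t)\le t\phi'(t)$ for all real $t$.

\begin{lemma}\label{lem:chain}
Let $v\in V_h$ satisfy $|v|_T\le\Lambda$ for all $T$. Put
$w=Q_h\phi(v)\in V_h$ and $\theta_T=\phi'(v_0(x_T))$. Then
$\frac13\theta_T\le\phi'(v_0)\le3\theta_T$ on $T$, and each of the quantities
\begin{gather*}
|w-\theta_Tv|_T,\qquad \|w_0-\phi(v_0)\|_{\infty,T},\qquad
\|\nabla_ww-\phi'(v_0)\nabla_wv\|_{\infty,T},\\
\big\|\nabla_w^2w-\phi'(v_0)\nabla_w^2v
-\phi''(v_0)\nabla v_0\otimes\nabla v_0\big\|_{\infty,T}
\end{gather*}
is at most $C\theta_T|v|_T^2/\Lambda$, with $C$ independent of $\Lambda$.
\end{lemma}

\begin{proof}
The face components in \eqref{compose} are single valued, so $w\in V_h$. Fix
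$T$. Let $\nu=|v|_T/\Lambda\le1$, and consider the weak function
$y=(v-v_0(x_T))/\Lambda$ on $T$. Since $|y|_T=\nu$ and $y_0(x_T)=0$, we have
\begin{equation}\label{ybounds}
|y_0|\le\nu\kappa,\quad |\nabla^jy_0|\le\nu\eps^{-j}\ \ (j\ge1)
\quad\text{on }B_T,\qquad
s_T(y)\le\nu\kappa^{k+1},
\end{equation}
and $|y_b|\le2\nu\kappa$ on $\pT$. The first claim follows from
$\phi'(v_0)=\theta_T\exp(y_0)$.

Let $R(t)=\exp(t)-1-t$. On $T$, the weak function $\phi(v)$ equals a constant
plus $\theta_Tv+\theta_T\Lambda R(y)$. Hence
\begin{equation}\label{split}
w=\text{const}+\theta_Tv+\theta_T\Lambda\,Q_hR(y).
\end{equation}
We claim that $m_T(R(y))\le C\nu^2$. The derivative $\nabla^jR(y_0)$ is the
sum of $R'(y_0)\nabla^jy_0$ and of terms in which $\exp(y_0)$ multiplies at
least two derivatives of $y_0$ of total order $j$. As
$|R'(y_0)|\le C\nu\kappa$, it is bounded by $C\nu^2\eps^{-j}$ for
$1\le j\le k+2$. On $\pT$, \eqref{ybounds} gives
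\begin{align*}
|R(y_0)-R(y_b)|&\le C\nu\kappa\,|y_0-y_b|\le C\nu^2\kappa^{k+2},\\
h|R'(y_0)\nabla y_0-R'(y_b)y_g|
&\le|R'(y_b)|\,h|\nabla y_0-y_g|+|R'(y_0)-R'(y_b)|\,h|\nabla y_0|\\
&\le C\nu^2\kappa^{k+2}.
\end{align*}
This proves the claim.

Now apply \eqref{consist} to $R(y)$. Together with \eqref{split}, it bounds
the first two quantities by $C\theta_T\Lambda\nu^2$, as required. It also
shows that, on $T$,
\[
\nabla_w^2Q_hR(y)=R'(y_0)\nabla^2y_0
+\exp(y_0)\nabla y_0\otimes\nabla y_0+O(\nu^2).
\]
By \eqref{lift} and \eqref{kappa},
\[
|R'(y_0)|\,|\nabla^2y_0-\nabla_w^2y|\le C\nu^2h^{-2}\kappa^{k+2}\le C\nu^2 .
\]
We may therefore replace $\nabla^2y_0$ by $\nabla_w^2y$. Inserting the result
in \eqref{split}, and using $\theta_T(1+R'(y_0))=\phi'(v_0)$ and
$\phi''=\phi'/\Lambda$, we obtain the bound for the Hessian. The gradient is
treated in the same way, starting from
$\nabla_wQ_hR(y)=R'(y_0)\nabla y_0+O(\nu^2)$.
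\end{proof}

\section{Preparation for Error Estimates}\label{sec:prep}

With $\lambda=4\mu(\ell)/\ell^2$, define the sup- and inf-convolutions
\[
u^+(x)=\max_{y\in\R^d}\{u(y)-\lambda|x-y|^2\},\qquad
u^-(x)=\min_{y\in\R^d}\{u(y)+\lambda|x-y|^2\}.
\]
The next two lemmas are standard viscosity arguments. We include the proofs
because the coefficients have to be displaced.

\begin{lemma}\label{lem:conv}
We have $|u^\pm-u|\le\mu(\ell)$. Let $\rho(x)>\ell$, let
$z\in\overline\Omega$ with $|z-x|\le2\ell$, and let $\varphi$ be $C^2$ near
$x$.
\begin{itemize}
\item[(a)] If $u^+-\varphi$ has a local maximum at $x$, then
$F(z,u^+(x),\nabla\varphi(x),\nabla^2\varphi(x))\le C\mu(\ell)$.
\item[(b)] If $u^--\varphi$ has a local minimum at $x$, then
$F(z,u^-(x),\nabla\varphi(x),\nabla^2\varphi(x))\ge-C\mu(\ell)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y$ attain the extremum in $u^\pm(x)$, and let $r=|x-y|$. Then
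$\lambda r^2\le\mu(r)\le\max\{1,r/\ell\}\mu(\ell)$, which forces $r\le\ell/2$.
It follows that $|u^\pm(x)-u(x)|\le\mu(\ell)$ and
$|u^\pm(x)-u(y)|\le\mu(\ell)$. If $\rho(x)>\ell$, then $y\in\Omega$.

In case (a), the function $u(y')-\varphi(x')-\lambda|x'-y'|^2$ has a local
maximum at $(y',x')=(y,x)$. The theorem on sums \cite[Theorem 3.2]{CIL}
provides symmetric matrices $X$ and $Y$ with the following properties. The
pair $(p,Y)$, where $p=2\lambda(y-x)=\nabla\varphi(x)$, lies in the closed
second order superjet of $u$ at $y$. Also $X\le\nabla^2\varphi(x)$, and
\[
Y\xi\cdot\xi-X\zeta\cdot\zeta\le6\lambda|\xi-\zeta|^2
\qquad\text{for all }\xi,\zeta\in\R^d .
\]
Apply the last inequality to the columns of $\sigma^a(y)$ and $\sigma^a(z)$.
Since $|y-z|\le3\ell$, we get
\[
A^a(y):Y-A^a(z):X\le C\lambda\ell^2\le C\mu(\ell).
\]
Moreover $|b^a(y)-b^a(z)||p|\le C\lambda\ell^2$, and
\[
|c^a(y)u(y)-c^a(z)u^+(x)|+|f^a(y)-f^a(z)|\le C\mu(\ell).
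\]
All these bounds are uniform in $a$. Hence
\[
F(z,u^+(x),p,\nabla^2\varphi(x))\le F(z,u^+(x),p,X)
\le F(y,u(y),p,Y)+C\mu(\ell)\le C\mu(\ell).
\]
For (b), apply the same theorem to $\varphi(x')-u(y')-\lambda|x'-y'|^2$. Now
$(p,Y)$ lies in the closed subjet, $X\ge\nabla^2\varphi(x)$, and
$A^a(z):X-A^a(y):Y\le C\mu(\ell)$. The last chain of inequalities is
reversed, with $-C\mu(\ell)$ in place of $C\mu(\ell)$.
\end{proof}

\begin{lemma}\label{lem:smooth}
The function $u_\ell=\eta_\ell*u^+$ satisfies $|u_\ell-u|\le2\mu(\ell)$ and
$|\nabla^ju_\ell|\le C\mu(\ell)\ell^{-j}$ for $1\le j\le k+2$. If
$\rho(x)>2\ell$ and $|z-x|\le\ell$, then
\begin{equation}\label{smoothsub}
L^a_zu_\ell(x)\le f^a(z)+C\mu(\ell)\qquad\text{for all }a\in\mathcal A .
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds follow from $|u^+-u(x)|\le2\mu(\ell)$ on $B(x,\ell)$.
The function $u^++\lambda|\cdot|^2$ is convex. By Alexandrov's theorem
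\cite[Chapter 6]{EG}, $u^+$ has a second order expansion at almost every
point. Its distributional Hessian is the sum of this pointwise Hessian and a
positive semidefinite singular measure. Lemma~\ref{lem:conv}(a) gives
$L^a_zu^+\le f^a(z)+C\mu(\ell)$ almost everywhere in $B(x,\ell)$. As
$A^a(z)\ge0$, the inequality also holds in the sense of distributions. The
operator $L_z^a$ has constant coefficients, so mollification gives
\eqref{smoothsub}.
\end{proof}

Each of the constraints \eqref{c1} and \eqref{c2} is a family of linear
inequalities of the form
\begin{equation}\label{linear}
\mathcal Lv:=-A:\nabla^2_wv(x)-b\cdot\nabla_wv(x)+c\,v_0(x)\le\mathsf f,
\end{equation}
with $x\in T$, $A\ge0$, $c\ge0$, and $|A|+|b|+c\le C$. For \eqref{c2} we have
$A=0$, $b=0$, $c=1$ and $x=x_T$. We now find a function close to $u$ that
satisfies all constraints with a margin.

\begin{lemma}\label{lem:star}
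There is a constant $C_0\ge1$ with the following property. If \eqref{param}
holds and
\begin{equation}\label{tol}
\delta\ge C_0\,\mu(\ell)\,\eps/\ell ,
\end{equation}
then some $v^*\in V_h$ satisfies
\begin{equation}\label{star}
N_T(v^*)\le\delta/2,\qquad \mathcal Lv^*\le\mathsf f-\delta,\qquad
\|v_0^*-u\|_{\infty,\Omega_h}\le C(\delta+\mu(\ell))
\end{equation}
for all $T$ and for all the inequalities \eqref{linear}.
\end{lemma}

\begin{proof}
Let $\psi=u_\ell-C_1(\delta+\mu(\ell))\Psi$. For an interior element, a node
$x$ and $z\in Z(x)$, \eqref{smoothsub} and \eqref{barrier} give
\[
L_z^a\psi(x)\le f^a(z)+C\mu(\ell)-C_1(\delta+\mu(\ell)).
\]
For a boundary element we have $|x_T-\hat x_T|\le3\ell$, so
\[
\psi(x_T)\le g(\hat x_T)+5\mu(\ell)-C_1(\delta+\mu(\ell)).
\]
Fix $C_1$ so large that both inequalities hold with the margin $2\delta$.

Since $s_T(\psi)=0$, Lemma~\ref{lem:smooth} and \eqref{tol} imply
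\[
m_T(\psi)\le C\mu(\ell)\eps/\ell+CC_1(\delta+\mu(\ell))\eps
\le C\big(C_0^{-1}+C_1\ell\big)\delta .
\]
Set $v^*=Q_h\psi$. For $C_0$ large and $\ell_0$ small, \eqref{consist} shows
that $N_T(v^*)\le\delta/2$. It also shows that passing from $\psi$ to $v^*$
changes the left-hand side of each linear inequality by at most $\delta$, and
that $|v_0^*-\psi|\le\delta$. This proves \eqref{star}.
\end{proof}

\section{Error Estimates}\label{sec:err}

The two signs of the error are estimated by different arguments. The bound
from above holds for every admissible function.

\begin{theorem}\label{thm:upper}
Assume {\rm(A1)--(A3)} and \eqref{param}. Every admissible $v$ satisfies
\[
v_0\le u+C(\delta+\mu(\ell))\qquad\text{in }\Omega .
\]
\end{theorem}

\begin{proof}
Write $\Delta=\delta+\mu(\ell)$, $V=\eta_\eps*v_0$, and
$D=\{\rho>2\ell+\eps\}$.

On a boundary element, \eqref{c2} and \eqref{c3} give $v_0\le u+C\Delta$. This
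covers all points of $\Omega$ with $\rho\le2\ell$. If
$2\ell<\rho(y)\le2\ell+\eps$, then the ball $B(y,2\eps)$ lies in $\Omega$ and
meets a boundary element. By Lemma~\ref{lem:average}(a), $v_0\le u+C\Delta$
on this ball. Thus the assertion holds in $\Omega\setminus D$, and
\begin{equation}\label{onboundary}
V\le u+C\Delta\qquad\text{on }\partial D .
\end{equation}

Let $y\in D$, and choose $z\in Z$ with $|z-y|\le\eps/2$. Every node $x$ with
$|x-y|<\eps/2$ belongs to an interior element, because $h\le\eps/2$, and it
has $z\in Z(x)$. For fixed $a$, average the linear inequalities in \eqref{c1}
for this one $z$ with the weights of Lemma~\ref{lem:average}(b). The result
is
\begin{equation}\label{Vsub}
L^a_zV(y)\le f^a(z)+C\delta\qquad\text{for all }a\in\mathcal A .
\end{equation}

Put $\varphi=V-C_2\Delta\Psi$, and suppose that $\varphi-u^-$ has a positive
maximum over $\overline D$. If $C_2$ is large, then by \eqref{onboundary} the
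maximum is attained at some $y\in D$. Let $z$ be as above.Lemma~\ref{lem:conv}(b), the inequalities $u^-(y)<\varphi(y)$ and $c^a\ge0$,
and then \eqref{Vsub} and \eqref{barrier} give
\[
-C\mu(\ell)\le F(z,\varphi(y),\nabla\varphi(y),\nabla^2\varphi(y))
\le C\delta-C_2\Delta .
\]
This is impossible for large $C_2$. Hence $V\le u+C\Delta$ in $D$. Finally
$|v_0-V|\le C\delta$ in $D$, by Lemma~\ref{lem:average}(a).
\end{proof}

Comparing the objective at $u_h$ and at $v^*$ would now give an $L^1$
estimate. To get more, we perturb $u_h$ in a direction that is largest where
$u_h$ is too small.

\begin{theorem}\label{thm:exp}
Assume {\rm(A1)--(A3)}, \eqref{param} and \eqref{tol}. Let $u_h$ be a WG
solution, and let $e_h=\{e_0,e_b,e_g\}=v^*-u_h$. There is a constant $K$ such
that
\begin{equation}\label{moment}
\int_{\Omega_h}\exp\Big(\frac{e_0}{K\delta}\Big)\le2|\Omega_h| .
\end{equation}
\end{theorem}

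\begin{proof}
By \eqref{c3} and \eqref{star}, $|e_h|_T\le2C_*\delta$. Let $K\ge2C_*$, take
$\Lambda=K\delta$ in \eqref{phi}, and put
\[
w=Q_h\phi(e_h),\qquad \theta_T=\phi'(e_0(x_T)),\qquad
E=\max_{T}\max_{x\in T}\phi'(e_0(x)),\qquad t=1/E .
\]
Lemma~\ref{lem:chain} applies to $e_h$, and its four remainders are at most
$C\theta_T\delta/K$. We show that $u_h+tw$ is admissible if $K$ is large.

On an element $T$ we have $0<t\theta_T\le1$ and
\[
u_h+tw=(1-t\theta_T)u_h+t\theta_Tv^*+t(w-\theta_Te_h).
\]
Therefore
\[
N_T(u_h+tw)\le(1-t\theta_T)\delta
+t\theta_T\Big(\frac\delta2+\frac{C\delta}K\Big)\le\delta
\]
for large $K$. This is \eqref{c3}.

Next consider one of the inequalities \eqref{linear}, at a point $x\in T$, and
let $\vartheta=\phi'(e_0(x))$. Lemma~\ref{lem:chain} gives, with all functions
evaluated at $x$,
\[
\mathcal Lw\le\vartheta\,\mathcal Le_h
-\phi''(e_0)\,A\nabla e_0\cdot\nabla e_0
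+c\big(\phi(e_0)-\phi'(e_0)e_0\big)+C\theta_T\delta/K .
\]
The second and third terms on the right are nonpositive. Since
$\theta_T\le3\vartheta$, the last term is at most $\vartheta\delta$ for large
$K$, uniformly over all the inequalities. Using $0<t\vartheta\le1$ and
\eqref{star}, we obtain
\[
\mathcal L(u_h+tw)\le(1-t\vartheta)\mathcal Lu_h
+t\vartheta(\mathcal Lv^*+\delta)\le\mathsf f .
\]
Thus \eqref{c1} and \eqref{c2} hold as well.

Because $u_h$ is within $\delta h^d$ of the maximum, it follows that
$t\int_{\Omega_h}w_0\le\delta h^d$. Denote the integral in \eqref{moment} by
$I$. The projection $Q_0$ preserves element means, so
$\int_{\Omega_h}w_0=K\delta(I-|\Omega_h|)$. Hence
\[
I\le|\Omega_h|+h^dE/K .
\]
On the element where $E$ is attained, $\phi'(e_0)\ge E/9$ by
Lemma~\ref{lem:chain}. Consequently
\begin{equation}\label{EI}
h^dE\le CI ,
\end{equation}
with $C$ independent of $K$. For large $K$ we get $I\le|\Omega_h|+I/2$, which
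is \eqref{moment}.
\end{proof}

\section{An Error Estimate in $L^\infty$}\label{sec:max}

We can now state the main result.

\begin{theorem}\label{thm:main}
Assume {\rm(A1)--(A3)}, \eqref{param} and \eqref{tol}. Then a WG solution
exists, and every WG solution satisfies
\begin{align}
\|u-u_0\|_{L^\infty(\Omega)}&\le C\big(\mu(\ell)+\delta|\log h|\big),
\label{main}\\
\|u-u_0\|_{L^p(\Omega)}&\le C\big(\mu(\ell)+p\,\delta\big),
\qquad1\le p<\infty .\label{mainp}
\end{align}
\end{theorem}

\begin{proof}
Existence follows from Lemmas~\ref{lem:star} and~\ref{lem:exist}.
Theorem~\ref{thm:upper} bounds $u_0-u$ from above. By \eqref{star},
\[
u-u_0\le e_0+C(\delta+\mu(\ell)).
\]
Inequalities \eqref{moment} and \eqref{EI} give $E\le Ch^{-d}$, that is,
$e_0\le K\delta\log(Ch^{-d})$. This proves \eqref{main}. For \eqref{mainp},
combine \eqref{moment} with $\max\{s,0\}^p\le p^p\exp(s)$.
\end{proof}

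The first consequence answers (Q1). Its parameters do not depend on the
equation.

\begin{corollary}\label{cor:conv}
Assume {\rm(A1)--(A3)}, and let $k\ge1$. Take $\eps=h^{k/(k+2)}$ and
$\ell=\delta=\eps^{1/2}$. Then WG solutions exist for all small $h$, and
$\|u-u_0\|_{L^\infty(\Omega)}\to0$ as $h\to0$.
\end{corollary}

\begin{proof}
Here $\eps/\ell=\delta$, so \eqref{tol} holds as soon as $C_0\mu(\ell)\le1$.
The right-hand side of \eqref{main} tends to zero.
\end{proof}

The second consequence, with $\beta=1$ and $k\ge3$, answers (Q2).

\begin{corollary}\label{cor:rate}
Assume {\rm(A1)--(A3)} with $\mu(r)=C_\mu r^\beta$, where $0<\beta\le1$. Take
$\ell=\eps=h^{k/(k+2)}$ and $\delta=C_\delta\eps^\beta$, with a fixed
$C_\delta\ge C_0C_\mu$. Then, for all small $h$,
\[
\|u-u_0\|_{L^\infty(\Omega)}\le CC_\delta\,h^{\beta k/(k+2)}|\log h|,\qquad
\|u-u_0\|_{L^p(\Omega)}\le CC_\delta\,p\,h^{\beta k/(k+2)} .
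\]
The choice $\delta=\eps^\beta|\log h|$ needs no knowledge of $C_0$ or $C_\mu$,
and gives the same estimates with $|\log h|$ in place of $C_\delta$.
\end{corollary}

\begin{proof}
With $\ell=\eps$, condition \eqref{tol} reads $\delta\ge C_0C_\mu\eps^\beta$.
Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
The limiting order $\beta$ cannot be exceeded in this class of problems. Take
$\sigma=0$, $b=0$, $c=1$ and $g=0$, so that $u=f$. Suppose that a method
evaluates $f$ at $O(h^{-d})$ points when given $f=0$. Some ball
$B(x_0,r)\subset\Omega$ with $r\ge h/C$ contains none of these points. The
method cannot distinguish $f=0$ from $f=\max\{r-|x-x_0|,0\}^\beta$, and so it
makes an error of at least $r^\beta/2$ on one of the two.
\end{remark}

\begin{remark}
Let $\Omega$ be convex and let $m\in C(\overline\Omega)$ be nonnegative. Let
$u\in C(\overline\Omega)$ be a convex viscosity solution of the
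Monge--Amp\`ere equation $\det\nabla^2u=m$, with $u=g$ on $\partial\Omega$.
Then $u$ solves \eqref{pde} with
\[
F(z,X)=\sup\big\{-B:X+d\,(m(z)\det B)^{1/d}:\
B=B^\top\ge0,\ \operatorname{tr}B=1\big\};
\]
see \cite{FJ}. Assumptions (A1) and (A2) hold, and \eqref{c1} becomes
\[
\nabla_w^2v(x)\ge0,\qquad \det\nabla_w^2v(x)\ge\max_{z\in Z(x)}m(z).
\]
Corollary~\ref{cor:conv} gives uniform convergence without strict convexity
of $u$ or positivity of $m$. Corollary~\ref{cor:rate} gives \eqref{headline}
whenever $u$ and $m^{1/d}$ belong to $C^{0,\beta}(\overline\Omega)$.
\end{remark}

\section{Implementation through Variable Reduction}\label{sec:impl}

The scheme is a single convex program with $O(h^{-d})$ unknowns. If
$\mathcal A$ is finite and $N_T$ is polyhedral, it is a linear program with
$O(h^{-d}\,\#\mathcal A)$ inequalities. Each of these has a bounded number of
nonzero coefficients.

The interior unknowns can be removed locally, as in \cite{MWYZ}. Given $v_b$
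and $v_g$ on $\pT$, let
\[
\Phi_T(v_b,v_g)=\max\Big\{\int_Tv_0:\ v_0\in P_k(T),\
\text{\eqref{c1}--\eqref{c3} hold on }T\Big\},
\]
with the value $-\infty$ if no such $v_0$ exists. The set of competitors is
compact by \eqref{c3}. The function $\Phi_T$ is concave, since the
constraints are jointly convex. As $v_0|_T$ occurs in no constraint of
another element, the scheme is equivalent to the following two steps.
\begin{description}
\item[Step 1.] Maximize $\sum_T\Phi_T(u_b,u_g)$ over the face unknowns.
\item[Step 2.] On each element, take for $u_0$ a maximizer in the definition
of $\Phi_T(u_b,u_g)$.
\end{description}

We close with the limits of what has been proved. The estimates are
asymptotic in $h$. We report no numerical experiments and make no claim about
the cost of solving the convex program. The boundary values must be attained
continuously. The analysis gives no order above one for smooth solutions. It
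also uses the convexity of $F$, and so does not cover Isaacs equations.

\begin{thebibliography}{99}\small

\bibitem{AM} N. E. Aguilera and P. Morin, \emph{On convex functions and the
finite element method}, SIAM J. Numer. Anal., 47 (2009).

\bibitem{BJ02} G. Barles and E. R. Jakobsen, \emph{On the convergence rate of
approximation schemes for Hamilton--Jacobi--Bellman equations}, M2AN Math.
Model. Numer. Anal., 36 (2002).

\bibitem{BJ05} G. Barles and E. R. Jakobsen, \emph{Error bounds for monotone
approximation schemes for Hamilton--Jacobi--Bellman equations}, SIAM J.
Numer. Anal., 43 (2005).

\bibitem{BS} G. Barles and P. E. Souganidis, \emph{Convergence of
approximation schemes for fully nonlinear second order equations}, Asymptotic
Anal., 4 (1991).

\bibitem{CIL} M. G. Crandall, H. Ishii, and P.-L. Lions, \emph{User's guide
to viscosity solutions of second order partial differential equations}, Bull.
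Amer. Math. Soc., 27 (1992).

\bibitem{DJ} K. Debrabant and E. R. Jakobsen, \emph{Semi-Lagrangian schemes
for linear and fully non-linear diffusion equations}, Math. Comp., 82 (2013).

\bibitem{dFVR} D. P. de Farias and B. Van Roy, \emph{The linear programming
approach to approximate dynamic programming}, Oper. Res., 51 (2003).

\bibitem{DK} H. Dong and N. V. Krylov, \emph{The rate of convergence of
finite-difference approximations for parabolic Bellman equations with
Lipschitz coefficients in cylindrical domains}, Appl. Math. Optim., 56
(2007).

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine
Properties of Functions}, CRC Press, 1992.

\bibitem{FJ} X. Feng and M. Jensen, \emph{Convergent semi-Lagrangian methods
for the Monge--Amp\`ere equation on unstructured grids}, SIAM J. Numer.
Anal., 55 (2017).

\bibitem{FL} X. Feng and T. Lewis, \emph{A narrow-stencil finite difference
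method for approximating viscosity solutions of Hamilton--Jacobi--Bellman
equations}, SIAM J. Numer. Anal., 59 (2021).

\bibitem{FV} W. H. Fleming and D. Vermes, \emph{Convex duality approach to
the optimal control of diffusions}, SIAM J. Control Optim., 27 (1989).

\bibitem{GT} D. Gallistl and N. T. Tran, \emph{Minimal residual
discretization of a class of fully nonlinear elliptic PDE}, arXiv preprint,
2024.

\bibitem{HER} F. Holtorf, A. Edelman, and C. Rackauckas, \emph{Stochastic
optimal control via local occupation measures}, arXiv preprint, 2022.

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully
nonlinear second-order elliptic partial differential equations}, J.
Differential Equations, 83 (1990).

\bibitem{JS} M. Jensen and I. Smears, \emph{On the convergence of finite
element methods for Hamilton--Jacobi--Bellman equations}, SIAM J. Numer.
Anal., 51 (2013).

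\bibitem{Kocan} M. Kocan, \emph{Approximation of viscosity solutions of
elliptic partial differential equations on minimal grids}, Numer. Math., 72
(1995).

\bibitem{KHJ} M. Korda, D. Henrion, and C. N. Jones, \emph{Convergence rates
of moment-sum-of-squares hierarchies for optimal control problems}, Systems
Control Lett., 100 (2017).

\bibitem{K00} N. V. Krylov, \emph{On the rate of convergence of
finite-difference approximations for Bellman's equations with variable
coefficients}, Probab. Theory Related Fields, 117 (2000).

\bibitem{K05} N. V. Krylov, \emph{The rate of convergence of
finite-difference approximations for Bellman equations with Lipschitz
coefficients}, Appl. Math. Optim., 52 (2005).

\bibitem{K14} N. V. Krylov, \emph{On the rate of convergence of difference
approximations for uniformly nondegenerate elliptic Bellman's equations},
Appl. Math. Optim., 69 (2014).

\bibitem{LHPT} J. B. Lasserre, D. Henrion, C. Prieur, and E. Tr\'elat,
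\emph{Nonlinear optimal control via occupation measures and LMI-relaxations},
SIAM J. Control Optim., 47 (2008).

\bibitem{MW} T. S. Motzkin and W. Wasow, \emph{On the approximation of linear
elliptic differential equations by difference equations with positive
coefficients}, J. Math. Physics, 31 (1953).

\bibitem{MWYZ} L. Mu, J. Wang, X. Ye, and S. Zhang, \emph{A weak Galerkin
finite element method for the Maxwell equations}, J. Sci. Comput., 65 (2015);
arXiv:1312.2309.

\bibitem{NSZ} M. Neilan, A. J. Salgado, and W. Zhang, \emph{Numerical
analysis of strongly nonlinear PDEs}, Acta Numer., 26 (2017).

\bibitem{SS} I. Smears and E. S\"uli, \emph{Discontinuous Galerkin finite
element approximation of Hamilton--Jacobi--Bellman equations with Cordes
coefficients}, SIAM J. Numer. Anal., 52 (2014).

\bibitem{Tch} V. Tchakaloff, \emph{Formules de cubatures m\'ecaniques \`a
coefficients non n\'egatifs}, Bull. Sci. Math., 81 (1957).

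\bibitem{WW14} C. Wang and J. Wang, \emph{An efficient numerical scheme for
the biharmonic equation by weak Galerkin finite element methods on polygonal
or polyhedral meshes}, Comput. Math. Appl., 68 (2014).

\bibitem{WW18} C. Wang and J. Wang, \emph{A primal-dual weak Galerkin finite
element method for second order elliptic equations in non-divergence form},
Math. Comp., 87 (2018).

\bibitem{WY} J. Wang and X. Ye, \emph{A weak Galerkin finite element method
for second-order elliptic problems}, J. Comput. Appl. Math., 241 (2013).

\end{thebibliography}
\end{document}
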